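\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BE}{\mathrm{BE}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\qmq}[1]{\quad\mbox{#1}\quad}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title{On Strong Embeddings with Bounded Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhattacharjee and Goldstein used Stein's method to couple a random walk to a Brownian motion at rate $\log n$, for a class of finitely supported steps with vanishing third moment. We show that the third moment condition characterizes a stronger property. For steps having an exponential moment, it holds if and only if there is a single coupling in which the error at time $k$ has an exponential moment bounded uniformly in $k$. We also give necessary and sufficient conditions on the step $\e$ for the error to be bounded in $L^p$, for every $p\ne1$, and to be bounded in probability. The latter is possible exactly when $\E\e^2\log(1+|\e|)<\infty$. All our couplings are stationary.
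\end{abstract}

\section{Introduction}

Let $\e$ be a random variable with mean zero and variance one, and let $S_k=\e_1+\cdots+\e_k$, with $S_0=0$, be the random walk whose steps are independent copies of $\e$. The strong embedding problem asks how close to this walk a standard Brownian motion $(B_t)_{t\ge0}$ can be placed.

Strassen \cite{Str} achieved $S_k-B_k=o(\sqrt{k\log\log k})$ almost surely. When $\E|\e|^r<\infty$ for some $r>2$, Koml\'os, Major and Tusn\'ady \cite{KMT} and Major \cite{Maj} achieved $o(k^{1/r})$. To describe the case of exponential moments we follow \cite{BG}, and say that Strong Embedding (SE) holds for $\e$ when there are positive constants $C,K$ and $\lambda$ and, for each $n$, a coupling with
\begin{equation}\label{eq:SE}
P\Big(\max_{0\le k\le n}|S_k-B_k|\ge C\log n+x\Big)\le Ke^{-\lambda x}\qmq{for all $x\ge0$.}
\end{equation}

\begin{thm}[KMT approximation \cite{KMT}]\label{thm:KMT}
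If $\E e^{\theta|\e|}<\infty$ for some $\theta>0$, then SE holds for $\e$.
\end{thm}

Chatterjee \cite{Cha} found a proof for the simple random walk through Stein's method, and his approach was extended as follows.

\begin{thm}[Bhattacharjee and Goldstein \cite{BG}]\label{thm:BG}
If $\e$ takes finitely many values, all nonzero, and $\E\e^3=0$, then SE holds for $\e$.
\end{thm}

For later work in this line see Krishnapur \cite{Kri}, and Ye and Austern \cite{YA}, who obtain computable bounds for all bounded steps at the cost of a second logarithm. Li and Wu \cite{LW} treat dependent steps and give a recent account of the literature.

By B\'artfai \cite{Bar}, the order $\log n$ of the \emph{largest} error in \eqref{eq:SE} cannot be lowered unless $\e$ is Gaussian. That obstruction comes from rare stretches of the path, and it does not force the error at a given time to grow. Indeed, if the coupling may depend on the time $k$, then the error at that time can be kept bounded. This holds in $L^p$, $p\ge1$, when $\E|\e|^{2+p}<\infty$, by Rio \cite{Rio} and Bobkov \cite{Bob}. It holds in the form $\E\exp(\lambda|S_k-B_k|)\le8$ for bounded $\e$ with $\E\e^3=0$, by Theorem 2.1 of \cite{BG}. See \cite{MZ} for the role of the third moment in such quantile couplings.

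Here we determine when one coupling can serve all times. We say that Bounded Embedding holds for $\e$ in the sense $\BE_0$, $\BE_p$ with $p>0$, or $\BE_{\exp}$, if $(S_k)_{k\ge0}$ and $(B_t)_{t\ge0}$ can be constructed on one space so that, respectively,
\[
(S_k-B_k)_{k\ge0}\mbox{ is tight},\qquad \sup_k\E|S_k-B_k|^p<\infty,\qquad\mbox{or}\qquad \sup_k\E e^{\lambda|S_k-B_k|}<\infty
\]
for some $\lambda>0$.

\begin{thm}\label{thm:exp}
$\BE_{\exp}$ holds for $\e$ if and only if $\E e^{\theta|\e|}<\infty$ for some $\theta>0$ and $\E\e^3=0$.
\end{thm}

By a union bound, the coupling in $\BE_{\exp}$ satisfies
\[
P\Big(\max_{k\in A}|S_k-B_k|\ge\lambda^{-1}\log|A|+x\Big)\le Ke^{-\lambda x}\qmq{for all $x\ge0$}
\]
for every nonempty finite set $A$ of times, however large its elements. The choice $A=\{1,\dots,n\}$ gives SE. Theorem \ref{thm:exp} therefore removes the assumptions on the support from Theorem \ref{thm:BG}, reaches a conclusion stronger than that of Theorem \ref{thm:KMT}, and shows that its remaining hypotheses are necessary for that conclusion.

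Weaker forms of boundedness turn out not to need a third moment at all.

\begin{thm}\label{thm:p}
The following hold for every $\e$ with mean zero and variance one.
\begin{enumerate}
\item[(a)] $\BE_0$ holds if and only if $\E\e^2\log(1+|\e|)<\infty$.
\item[(b)] For $0<p<1$, $\BE_p$ holds if and only if $\E|\e|^{2+p}<\infty$.
\item[(c)] For $p>1$, $\BE_p$ holds if and only if $\E\big[|\e|^{2+p}/\log(2+|\e|)\big]<\infty$ and $\E\e^3=0$.
\end{enumerate}
\end{thm}

The normalization of $\e$ is no restriction, since $\BE_0$ forces $S_k/\sqrt k$ to be asymptotically standard normal. The conditions in (a) and (b) are those found by Heyde \cite{Hey} for the convergence of weighted series of Kolmogorov distances in the central limit theorem. We do not obtain the exact moment condition at the transition point $p=1$. If $\E|\e|^r<\infty$ for some $r>3$, then part (c) and Lemma \ref{lem:third} show that $\BE_1$ is equivalent to $\E\e^3=0$.

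Our couplings have additional structure. A \emph{stationary embedding} is a stationary sequence $(\e_k,Z_k,U_k)_{k\in\Z}$ in $\R^3$ such that the $\e_k$ are independent copies of $\e$, the $Z_k$ are independent standard normal variables, and
\begin{equation}\label{eq:cob}
\e_k-Z_k=U_k-U_{k-1}\qmq{for all $k\in\Z$.}
\end{equation}
Set $B_k=Z_1+\cdots+Z_k$ and interpolate by independent Brownian bridges. Then $S_k-B_k=U_k-U_0$. Thus a stationary embedding yields $\BE_0$, and it yields $\BE_p$ or $\BE_{\exp}$ when $U_0$ has the corresponding moment. Every sufficiency claim above is proved in this way.

The construction is a pathwise form of Lindeberg's replacement method \cite{Lin}. We replace one step of a Gaussian walk by $\e$, and adjust the later Gaussian steps so that the effect dies out. The adjustment uses either the maximal coupling of Griffeath \cite{Gri} and S.~Goldstein \cite{SGol}, or a coupling by time reversal. After inversion of time, the process behind the latter is that of F\"ollmer \cite{Fol} and of Eldan's stochastic localization \cite{Eld}, which was applied to the central limit theorem in \cite{EMZ}. For Lindeberg's method in transport distance at a single time, see Fang, Koike and Su \cite{FKS}.

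The most delicate point is necessity in Theorem \ref{thm:p}(a). Tightness gives no moment bound on the error, so we need statistics that detect a small change of variance but tolerate arbitrary changes of the path on a small set of times. These are built by induction in Lemma \ref{lem:test}.

The paper proceeds as follows. Section \ref{sec:one} gives the two couplings for a single step. Section \ref{sec:rep} assembles them into stationary embeddings. Theorems \ref{thm:exp} and \ref{thm:p} are proved in Sections \ref{sec:exp} and \ref{sec:p}. The letters $c$ and $C$ denote positive constants that may depend on $p$ and the law of $\e$, and may change from line to line. We write $\|\cdot\|_q$ for the $L^q$ norm.

\section{Bounds for couplings to Gaussian walks}\label{sec:one}

A \emph{one step coupling} is a joint construction of $\e$ and two sequences $\xi=(\xi_i)_{i\ge1}$ and $\xi'=(\xi_i')_{i\ge1}$, each consisting of independent standard normal variables, in which $\xi$ is independent of $\e$. Its errors are
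\begin{equation}\label{eq:D}
D_s=Y_s-Y_s',\qmq{where}Y_s=\e+\sum_{i=1}^s\xi_i,\quad Y_s'=\sum_{i=1}^{s+1}\xi_i',\quad s=0,1,\dots.
\end{equation}
We give two such couplings. In the first the errors are rarely nonzero, and in the second they are small.

\begin{thm}\label{thm:max}
There is a one step coupling for which $\sum_sP(D_s\ne0)<\infty$ if $\E\e^2\log(1+|\e|)<\infty$, and $\sum_s\E|D_s|^p<\infty$ if $0<p<1$ and $\E|\e|^{2+p}<\infty$.
\end{thm}

\begin{thm}\label{thm:rev}
Let $W$ be a standard Brownian motion independent of $\e$, and set
\begin{equation}\label{eq:b}
Y(u)=\e+W(u)\qmq{and}b(u)=\E[\e\mid Y(u)]-\frac{Y(u)}{u+1}.
\end{equation}
On the same space there is a one step coupling for which
\[
D_s=(s+1)\int_s^\infty\frac{b(u)}{u(u+1)}\,du\qmq{for all $s\ge1$.}
\]
\end{thm}

Conditional expectations given $Y(u)$ are always taken in the version given by Bayes' formula. The next lemma will be used to bound $b(u)$. It is the only place in the construction where the vanishing of the third moment is needed.

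\begin{lem}\label{lem:taylor}
Suppose $\E\e^3=0$. For $\kappa\in(0,1]$, $u\ge1$, $a\in[\sqrt u,\infty]$ and $y\in\R$ let
\[
z=y/u,\qquad\delta=|z|+u^{-1/2}\qmq{and}\Gamma=\E\big[(1+|\e|)^{3+\kappa}e^{|z|(|\e|\wedge a)}\big].
\]
There are universal positive constants $c_0$ and $C_0$ such that if $\Gamma\delta^{2+\kappa}\le c_0$, then
\[
\Big|\E\big[\e\,\big|\,Y(u)=y,\ |\e|\le a\big]-\frac y{u+1}\Big|\le C_0\Gamma\delta^{2+\kappa}.
\]
\end{lem}

\begin{proof}
The conditional expectation equals $\E[\e L]/\E L$, where $L=\exp(\e z-\e^2/(2u))\ind(|\e|\le a)$. Write
\[
L=1+\e z+\frac{\e^2}2\Big(z^2-\frac1u\Big)+\rho\qmq{and}t=|\e|\delta.
\]
Constants in this proof are universal. If $t\le1$, then $|\e|\le\sqrt u\le a$, and Taylor's formula gives $|\rho|\le Ct^3$. If $t>1$, then $|\rho|\le L+Ct^2$. In both cases $|\rho|\le Ct^{2+\kappa}e^{|z|(|\e|\wedge a)}$, so $\E|\rho|+\E|\e\rho|\le C\Gamma\delta^{2+\kappa}$. By the assumptions on the first three moments,
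\[
\E[\e L]=z+\E[\e\rho]\qmq{and}\E L=1+\frac12\Big(z^2-\frac1u\Big)+\E\rho.
\]
As $\Gamma\ge1$, a small enough $c_0$ ensures that $\delta\le1$ and $\E L\ge1/2$. The ratio then differs from $z$ by at most $C(\delta^3+\Gamma\delta^{2+\kappa})$. Finally, $|z-y/(u+1)|\le\delta^3\le\Gamma\delta^{2+\kappa}$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:max}:}
The sequences $(Y_s)$ and $(Y_s')$ are to be Markov chains on $\R$ with the same transition kernel. Let $\mu_s$ and $\mu_s'$ be their laws at time $s$. The maximal coupling theorem \cite{SGol} states that two such chains can be coupled so that $P(Y_s=Y_s')=(\mu_s\wedge\mu_s')(\R)$ for every $s$. The law of $Y_s$ restricted to the event $\{Y_s=Y_s'\}$ is dominated by $\mu_s\wedge\mu_s'$ and has the same mass, so it equals $\mu_s\wedge\mu_s'$. On the complementary event $Y_s$ and $Y_s'$ therefore have laws $(\mu_s-\mu_s')^+$ and $(\mu_s-\mu_s')^-$. Hence, for $0\le p<1$, with $|y|^0=1$,
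\[
\E\big[|D_s|^p;D_s\ne0\big]\le\int|y|^p\,|\mu_s-\mu_s'|(dy).
\]

Let $g$ be the standard normal density. Taylor's formula for $|h|\le1$, and the triangle inequality for $|h|>1$, give
\[
\int|w|^p\Big|g(w-h)-g(w)+hg'(w)-\frac{h^2}2g''(w)\Big|\,dw\le C\min(h^2,|h|^3).
\]
For $s\ge1$ the densities of $Y_s/\sqrt s$ and $Y_s'/\sqrt s$ are $\E g(w-\e/\sqrt s)$ and $\E g(w-\xi_1'/\sqrt s)$. Since $\e$ and $\xi_1'$ share their first two moments,
\[
\E\big[|D_s|^p;D_s\ne0\big]\le Cs^{p/2}\Big(\E\min\Big(\frac{\e^2}s,\frac{|\e|^3}{s^{3/2}}\Big)+\frac1{s^{3/2}}\Big).
\]
Sum over $s\ge1$, splitting the sum inside the expectation at $s=\e^2$. The result is at most $C(1+\E\e^2\log(1+|\e|))$ when $p=0$, and at most $C(1+\E|\e|^{2+p})$ when $0<p<1$. The term with $s=0$ is finite as $D_0\in L^2$.
\qed

\medskip
\noindent\textit{Proof of Theorem \ref{thm:rev}:}
Let $\mathcal G_u=\sigma(Y(v):v\ge u)$. The increments of $W$ after time $u$ are independent of $(\e,W(u))$, so
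\[
h(u):=\E\Big[\frac{W(u)}u\,\Big|\,\mathcal G_u\Big]=\frac{Y(u)-\E[\e\mid Y(u)]}u=\frac{Y(u)}{u+1}-\frac{b(u)}u.
\]
As $\E|h(u)|\le u^{-1/2}$, the process $N(t)=W(t)-\int_0^th(u)\,du$ is well defined.

For $0<u\le t$, the conditional mean of $W(u)/u$ given $\e$ and $(W(v))_{v\ge t}$ is $W(t)/t$. Thus $\E[W(u)/u\mid\mathcal G_t]=\E[h(u)\mid\mathcal G_t]=h(t)$, and for $0\le r\le t$,
\[
\E[N(t)-N(r)\mid\mathcal G_t]=(t-r)h(t)-(t-r)h(t)=0.
\]
Also, $N(t)-N(r)$ is $\mathcal G_r$ measurable. For each fixed $T$ it follows that $N(T)-N(T-r)$, $0\le r\le T$, is a continuous martingale in the filtration $(\mathcal G_{T-r})$. Its quadratic variation is $r$, so it is a Brownian motion by L\'evy's characterization. Since $T$ is arbitrary, $N$ is a standard Brownian motion.

Define
\[
Y'(s)=-(s+1)\int_s^\infty\frac{dN(u)}{u+1},\qquad s\ge0.
\]
This is a centered Gaussian process with covariance $1+\min(s,t)$. Therefore $Y_s=Y(s)$ and $Y_s'=Y'(s)$, $s=0,1,\dots$, define a one step coupling through \eqref{eq:D}. As $dY=dN+h\,du$,
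\[
d\Big(\frac{Y(u)}{u+1}\Big)=\frac{dN(u)}{u+1}-\frac{b(u)}{u(u+1)}\,du.
\]
Now integrate over $[s,\infty)$, noting that $Y(u)/(u+1)\to0$ and $\|b(u)\|_2\le2$.
\qed

\section{The Replacement Step}\label{sec:rep}

A one step coupling turns a Gaussian sequence into a copy of $\e$ followed by a Gaussian sequence independent of it. The operation can therefore be repeated indefinitely.

\begin{thm}\label{thm:rep}
Given a one step coupling, there is a stationary sequence $(\e_k,(D_s^k)_{s\ge0})_{k\in\Z}$ of copies of $(\e,(D_s)_{s\ge0})$ with the following properties. The $\e_k$ are independent, and for all $k\in\Z$ and $n\ge1$,
\begin{equation}\label{eq:tel}
\sum_{s=0}^{n-1}D_s^{k-s}=\e_{k-n+1}+\cdots+\e_k-G_{k,n}\qmq{where}G_{k,n}\sim\mathcal N(0,n).
\end{equation}
If the series $U_k=\sum_{s\ge0}D_s^{k-s}$ converges almost surely, then \eqref{eq:cob} defines a stationary embedding.
\end{thm}

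\begin{proof}
Using a regular conditional distribution, realize the one step coupling as $(\e,\xi)=F(\xi',V)$, where $F$ is measurable and $V$ is uniform on $[0,1]$ and independent of $\xi'$. Let $\xi^0$ be distributed as $\xi'$, let $V_1,V_2,\dots$ be independent uniform variables independent of $\xi^0$, and set
\[
(\e_k,\xi^k)=F(\xi^{k-1},V_k).
\]
By induction, $\e_1,\dots,\e_k,\xi^k$ are independent and $\xi^k$ has the law of $\xi^0$. The Markov chain $(\xi^{k-1},V_k)$ is thus stationary, and we extend it to all $k\in\Z$. Put
\[
D_s^k=\e_k+\sum_{i=1}^s\xi_i^k-\sum_{i=1}^{s+1}\xi_i^{k-1}.
\]
The sum in \eqref{eq:tel} telescopes, with $G_{k,n}=\sum_{i=1}^n\xi_i^{k-n}$.

For large $l$, subtract \eqref{eq:tel} for the pair $(k-1,k+l-1)$ from \eqref{eq:tel} for the pair $(k,k+l)$. The right hand side becomes $\e_k-\xi_{k+l}^{-l}$. Letting $l\to\infty$ gives
\[
Z_k:=\e_k-U_k+U_{k-1}=\lim_{l\to\infty}\xi_{k+l}^{-l}\qmq{almost surely.}
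\]
For each $l$ the variables $\xi_{k+l}^{-l}$, $k>-l$, are independent and standard normal. Hence so are the $Z_k$. Stationarity is inherited from the chain.
\end{proof}

For the coupling of Theorem \ref{thm:rev} we use this result in the following form.

\begin{lem}\label{lem:split}
Suppose that $|b(u)|\le f_1(u)+f_2(u)$ for $u\ge n_0\ge1$, where each $f_i(u)$ is a nonnegative measurable function of $(u,Y(u))$ with $\int_{n_0}^\infty\E f_i(u)\,du<\infty$. Then there is a stationary embedding such that, for every integer $n\ge n_0$,
\[
|U_0|\le|\widetilde S_n|+|G_n|+R_{n,1}+R_{n,2},
\]
where $\widetilde S_n$ has the law of $S_n$, $G_n\sim\mathcal N(0,n)$, and $\|R_{n,i}\|_q\le\int_n^\infty\|f_i(u)\|_q\,du$ for all $1\le q\le\infty$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:rep} to the coupling of Theorem \ref{thm:rev}, letting $F$ generate $W$ along with $(\e,\xi)$. Step $k$ then carries its own copies $f_i^k$ of the $f_i$, and
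\[
\sum_{s\ge n}|D_s^{-s}|\le R_{n,1}+R_{n,2}\qmq{where}R_{n,i}=\sum_{s\ge n}\int_s^\infty f_i^{-s}(u)\,\frac{du}u.
\]
At most $u$ integers lie in $[n,u]$, so Minkowski's inequality gives the bound on $\|R_{n,i}\|_q$. The case $q=1$ shows that the series for $U_0$ converges. Its first $n$ terms are given by \eqref{eq:tel}.
\end{proof}

Conversely, nothing is lost by restricting attention to stationary embeddings. This is a variant of the fact that a tight cocycle is a coboundary, see \cite{Sch}.

\begin{lem}\label{lem:stat}
If $\BE_0$ holds, then a stationary embedding exists. If $\BE_p$ holds for some $p>0$, then one exists with $\E|U_0|^p<\infty$.
\end{lem}

\begin{proof}
Let $\nu_n$ be the average of the laws of the first $n$ shifts of the sequence $(\e_k,B_k-B_{k-1},S_k-B_k)_{k\ge1}$. Each coordinate is tight under $(\nu_n)$, so a subsequence converges weakly on $(\R^3)^{\mathbb N}$, and the limit is shift invariant. The laws of the first two component sequences pass to the limit, as does the closed relation \eqref{eq:cob}. So does a bound on the $p$th absolute moment of the third component, by lower semicontinuity. Now extend the limit to a stationary sequence indexed by $\Z$.
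\end{proof}

\section{Proof of Theorem \ref{thm:exp}}\label{sec:exp}

We begin with the obstruction created by the third moment.

\begin{lem}\label{lem:third}
If $\E|\e|^3<\infty$ and $\BE_1$ holds, then $\E\e^3=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:stat} there is a stationary embedding with $U_0\in L^1$. Let $a_k=(1-|k|/n)_+$. Summation by parts gives
\[
\sum_ka_k(\e_k-Z_k)=\frac1n\sum_{k=0}^{n-1}U_k-\frac1n\sum_{k=-n}^{-1}U_k.
\]
By the ergodic theorem both averages converge in $L^1$ to the same limit, the conditional mean of $U_0$ given the invariant $\sigma$-field. With $t=n^{-1/2}$ we obtain
\[
\E\exp\Big(it\sum_ka_k\e_k\Big)-\E\exp\Big(it\sum_ka_kZ_k\Big)=o(t).
\]
On the other hand, $\log\E e^{ix\e}=-x^2/2-ix^3\E\e^3/6+o(|x|^3)$ as $x\to0$, while $\sum a_k^2\sim2n/3$ and $\sum a_k^3\sim n/2$. The same difference therefore equals $-ie^{-1/3}t\,\E\e^3/12+o(t)$.
\end{proof}

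\noindent\textit{Proof of Theorem \ref{thm:exp}:}
If $\BE_{\exp}$ holds, then $\e_1=B_1+(S_1-B_1)$ has an exponential moment, and $\E\e^3=0$ by Lemma \ref{lem:third}.

Conversely, assume these two conditions, and let $\delta(u)=|Y(u)|/u+u^{-1/2}$ for $u\ge1$. Apply Lemma \ref{lem:taylor} with $\kappa=1$ and $a=\infty$. Since $\Gamma$ is bounded for $|z|\le\theta/2$, there is $c_1>0$ such that
\[
|b(u)|\le f_1(u)+f_2(u)\qmq{with}f_1(u)=C\delta(u)^3,\quad f_2(u)=|b(u)|\ind(\delta(u)>c_1).
\]
For $n\ge1$ we have $\|\e\|_{3n}\le Cn$ and $\|W(u)\|_{3n}\le C\sqrt{nu}$, so
\[
\|f_1(u)\|_n\le C(n/u)^{3/2}\qmq{for all $u\ge n$.}
\]
Further, $P(\delta(u)>c_1)\le Ce^{-cu}$ and $\|b(u)\|_2\le2$, so $\E f_2(u)\le Ce^{-cu}$ by the Cauchy--Schwarz inequality.

Lemma \ref{lem:split} now gives a stationary embedding with $\|R_{n,1}\|_n\le C_1n$ and $\E R_{n,2}\le Ce^{-cn}$ for all $n\ge1$. By Markov's inequality,
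\[
P(R_{n,1}>eC_1n)\le e^{-n}\qmq{and}P(R_{n,2}>n)\le Ce^{-cn}.
\]
Chernoff's bound gives $P(|\widetilde S_n|>n)+P(|G_n|>n)\le Ce^{-cn}$. Hence $P(|U_0|>(3+eC_1)n)\le Ce^{-cn}$ for all $n$, and $U_0$ has an exponential moment. Finally, $\E e^{\lambda|S_k-B_k|}\le\E e^{2\lambda|U_0|}$ for every $k$.
\qed

\section{Proof of Theorem \ref{thm:p}}\label{sec:p}

We treat (b) and (c) first, as (a) requires one more lemma.

\medskip
\noindent\textit{Proof of Theorem \ref{thm:p}(b):}
If $\E|\e|^{2+p}<\infty$, apply Theorem \ref{thm:rep} to the coupling of Theorem \ref{thm:max}. As $p<1$,
\[
\E\Big(\sum_s|D_s^{-s}|\Big)^p\le\sum_s\E|D_s|^p<\infty,
\]
so we obtain a stationary embedding with $\E|U_0|^p<\infty$.

Conversely, take such an embedding from Lemma \ref{lem:stat}, and let $\varphi(t)=\E e^{it\e}$. For all $n$ and $t>0$,
\[
|\varphi(t)^n-e^{-nt^2/2}|\le\E|e^{it(U_n-U_0)}-1|\le4\,\E\min(t|U_0|,1).
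\]
Choose $n=\lfloor t^{-2}\rfloor$. Then $n(\log\varphi(t)+t^2/2)\to0$ as $t\to0$, so for $t$ in some interval $(0,t_0)$ the left hand side is at least
\[
ct^{-2}|\log\varphi(t)+t^2/2|\ge ct^{-2}\E\big[\cos(t\e)-1+t^2\e^2/2\big]-Ct^2.
\]
The function $\cos x-1+x^2/2$ is nonnegative, and is at least $cx^2$ for $|x|\ge1$. Thus
\[
\E[\e^2;|\e|>1/t]\le C\,\E\min(t|U_0|,1)+Ct^2.
\]
Multiplying by $t^{-1-p}$ and integrating over $(0,t_0)$ yields $\E|\e|^{2+p}\le C(1+\E|U_0|^p)$.
\qed

\medskip
\noindent\textit{Proof of Theorem \ref{thm:p}(c):}
Suppose first that $\BE_p$ holds, and take a stationary embedding with $\E|U_0|^p<\infty$. For large $y$ let $n=\lfloor y^2/(32(p+1)\log y)\rfloor$. For $1\le i\le n$ the events
\[
\Big\{|\e_i|>y,\ \max_{j\le n,\,j\ne i}|\e_j|\le y,\ |S_n-\e_i|\le y/2\Big\}
\]
are disjoint. By independence and Chebyshev's inequality, each has probability at least $(1-5n/y^2)P(|\e|>y)$. Consequently
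\begin{align*}
\frac n2P(|\e|>y)\le P(|S_n|>y/2)&\le P(|U_n-U_0|>y/4)+P(|B_n|>y/4)\\
&\le2P(|U_0|>y/8)+2y^{-p-1}.
\end{align*}
Integrating against $y^{p-1}dy$ shows that $\E[|\e|^{2+p}/\log(2+|\e|)]<\infty$. As $p>1$, it follows that $\E|\e|^3<\infty$, and Lemma \ref{lem:third} gives $\E\e^3=0$.

Now assume these two conditions. Fix $\kappa\in(0,1)$ with $\kappa<p-1$, so that $\E|\e|^{3+\kappa}<\infty$, and set $K=2p+3$ and $\eta=\kappa/(8K)$. For large $u$ let
\[
a(u)=\eta\sqrt{u\log u}\qmq{and}A_u=\big\{|\e|\le a(u),\ |Y(u)|\le K\sqrt{u\log u}\big\}.
\]
We split $b(u)=\E[\e-Y(u)/(u+1)\mid Y(u)]$ according to whether $A_u$ occurs. For $a=a(u)$ and $|y|\le K\sqrt{u\log u}$, the quantities in Lemma \ref{lem:taylor} satisfy $\Gamma\le Cu^{\kappa/8}$ and $\delta\le C\sqrt{(\log u)/u}$. Hence, for all large $u$, we have $|b(u)|\le f_1(u)+f_2(u)$ with
\[
f_1(u)=Cu^{-1-\kappa/4}\qmq{and}f_2(u)=\E\Big[\Big(|\e|+\frac{|W(u)|}{u+1}\Big)\ind(A_u^c)\,\Big|\,Y(u)\Big].
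\]
On $A_u^c$, either $|\e|>a(u)$ or $|W(u)|>(K-1)\sqrt{u\log u}$. Using independence in the first case and the Cauchy--Schwarz inequality in the second,
\[
\E f_2(u)\le2\,\E[|\e|;|\e|>a(u)]+Cu^{-(p+1)^2}.
\]

For large $y$ let $n=\lceil y^2/\log y\rceil$, so that $n\ge y$ and $a(n)\ge\eta y$. By Fubini's theorem,
\begin{equation}\label{eq:far}
\int_n^\infty\E f_2(u)\,du\le C\,\E\Big[\frac{|\e|^3}{\log(2+|\e|)};|\e|>\eta y\Big]+Cy^{-p-1}.
\end{equation}
In particular Lemma \ref{lem:split} applies. For large $y$ we have $R_{n,1}\le y$ and $P(|G_n|>Ky)\le2y^{-p-1}$. To bound $\widetilde S_n$, let $X=\e\ind(|\e|\le y)$ and $\lambda=(\log y)/(2y)$. Then, for large $y$,
\[
\E e^{\pm\lambda X}\le1+\frac{\lambda\E|\e|^3}{y^2}+\frac{\lambda^2}2+\frac{\lambda^3\sqrt y\,\E|\e|^3}6\le e^{\lambda^2}.
\]
As $n\lambda^2\le(\log y)/2$, Chernoff's bound gives $P(|\widetilde S_n|>Ky)\le nP(|\e|>y)+2y^{-p-1}$. Applying Markov's inequality and \eqref{eq:far} to $R_{n,2}$, we conclude that
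\[
P\big(|U_0|>(2K+2)y\big)\le\frac{Cy^2}{\log y}P(|\e|>y)+\frac Cy\,\E\Big[\frac{|\e|^3}{\log(2+|\e|)};|\e|>\eta y\Big]+Cy^{-p-1}.
\]
By the moment assumption, and as $p>1$, each term on the right is integrable at infinity against $y^{p-1}dy$. Thus $\E|U_0|^p<\infty$.
\qed

\medskip
We now prepare for (a). For $x,y\in\R^m$, with coordinates indexed by $0,\dots,m-1$, define the metric
\[
d_m(x,y)=\frac1m\sum_{k=0}^{m-1}\min(1,|x_k-y_k|).
\]
Let $\mathcal L_m$ be the class of functions on $\R^m$ that are $1$-Lipschitz for $d_m$ and are unchanged when one constant is added to all coordinates. Write $B^m=(B_0,\dots,B_{m-1})$. We call $\Phi\in\mathcal L_m$ centered if $\E\Phi(B^m)=0$. In that case $|\Phi|\le1$, since $d_m\le1$.

For bounded measurable $\Phi$, differentiating the density of the increments of $\sigma B^m$ gives
\begin{equation}\label{eq:score}
\partial\Phi:=\frac d{d\sigma}\E\Phi(\sigma B^m)\Big|_{\sigma=1}=\E\Big[\Phi(B^m)\sum_{k=1}^{m-1}\big((B_k-B_{k-1})^2-1\big)\Big].
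\end{equation}
The sum has variance at most $2m$, and a second differentiation gives
\begin{equation}\label{eq:second}
\Big|\frac{d^2}{d\sigma^2}\E\Phi(\sigma B^m)\Big|\le Cm\sup|\Phi|\qmq{for $1/2\le\sigma\le1$.}
\end{equation}
A statistic in $\mathcal L_m$ that looks at a single time scale can have $\partial\Phi$ of order one. The next lemma shows that the contributions of the different scales can be added without increasing the Lipschitz constant.

\begin{lem}\label{lem:test}
There are a universal constant $c>0$, integers $2\le m_0<m_1<\cdots$ with $m_{r+1}\le m_r^3$, and centered functions $\Phi_r\in\mathcal L_{m_r}$ such that $\partial\Phi_r\ge c\log m_r$ for all $r\ge0$.
\end{lem}

\begin{proof}
We argue by induction, noting that centering a function does not change $\partial$. For $m_0=2h$ large, the function
\[
-\frac1{4h}\sum_{k=0}^{h-1}\cos\Big(\frac{x_{k+h}-x_k}{\sqrt h}\Big)
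\]
lies in $\mathcal L_{m_0}$, and its mean at $\sigma B^{m_0}$ is $-e^{-\sigma^2/2}/4$. Centering it gives $\Phi_0$ with $\partial\Phi_0=e^{-1/2}/4>1/7$.

Now suppose that $m\ge m_0$ and that $\Phi\in\mathcal L_m$ is centered with $\partial\Phi\ge1/7$. Set
\[
\delta=1/\log m,\qquad q=\lceil(\log m)^6\rceil,\qquad L=q^2m\qmq{and}M=Lm.
\]
On $\R^M$ define a fine and a coarse version of $\Phi$ by
\begin{align*}
F(x)&=\frac1L\sum_{a=0}^{L-1}\Phi(x_{am},x_{am+1},\dots,x_{am+m-1}),\\
G(x)&=\frac1L\sum_{a=0}^{L-1}\Phi\big(L^{-1/2}(x_a,x_{a+L},\dots,x_{a+(m-1)L})\big).
\end{align*}
By stationarity of increments and Brownian scaling, $\partial F=\partial G=\partial\Phi$.

Partition $\{0,\dots,M-1\}$ into consecutive blocks $I$ of length $qm$. Let $F_I$ be the average of the $q$ terms of $F$ whose coordinates lie in $I$, so that $F$ is the average of the $F_I$. Put
\[
\mathcal T=\Big\{x\in\R^M:|F_I(x)|\le\delta\mbox{ and }\max_{k,l\in I}|x_k-x_l|\le\delta\sqrt L\mbox{ for every block }I\Big\}.
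\]
At $x=B^M$ the terms of $F_I$ are independent, have mean zero and are bounded by one. By Hoeffding's inequality and the reflection principle,
\begin{equation}\label{eq:typ}
P(B^M\notin\mathcal T)\le4Me^{-q\delta^2/8}\le4Me^{-(\log m)^4/8}.
\end{equation}

We claim that $F+G$ is $(1+3\delta)$-Lipschitz on $\mathcal T$. For $x,y\in\mathcal T$ let $u=x-y$ and
\[
\alpha_I=\frac1{|I|}\sum_{k\in I}\min(1,|u_k|),\qquad\beta_I=\frac1{|I|}\sum_{k\in I}\min\big(1,|u_k|/\sqrt L\big).
\]
The average of the $\alpha_I$ is $d_M(x,y)$, and the average of the $\beta_I$ bounds $|G(x)-G(y)|$. It is therefore enough to show that
\begin{equation}\label{eq:block}
|F_I(x)-F_I(y)|+\beta_I\le(1+3\delta)\alpha_I\qmq{for every $I$.}
\end{equation}
Suppose that $|u_k|\le1$ for some $k\in I$. Then $|u_l|\le1+2\delta\sqrt L\le3\delta\sqrt L$ for all $l\in I$, and so $\beta_I\le3\delta\alpha_I$. As $|F_I(x)-F_I(y)|\le\alpha_I$, we obtain \eqref{eq:block}. If there is no such $k$, then $\alpha_I=1$, and \eqref{eq:block} follows from $|F_I(x)-F_I(y)|\le2\delta$ and $\beta_I\le1$. The claim is proved.

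Consider the McShane extension \cite{McS}
\[
\Psi(x)=\inf_{y\in\mathcal T}\big\{F(y)+G(y)+(1+3\delta)d_M(x,y)\big\}.
\]
It agrees with $F+G$ on $\mathcal T$, and $|\Psi-F-G|\le6$ everywhere. Since $\mathcal T$ is invariant under adding a constant to all coordinates, $\Psi/(1+3\delta)$ lies in $\mathcal L_M$. Let $\widetilde\Phi$ be its centered version. By \eqref{eq:score}, \eqref{eq:typ} and the Cauchy--Schwarz inequality, provided $m_0$ is large,
\[
|\partial\Psi-2\partial\Phi|\le6\sqrt{2MP(B^M\notin\mathcal T)}\le\delta,\qmq{and hence}\partial\widetilde\Phi\ge2(1-7\delta)\,\partial\Phi\ge\frac17.
\]

Starting from $(m_0,\Phi_0)$, iterate the passage from $(m,\Phi)$ to $(M,\widetilde\Phi)$. For $m_0$ large we have $m_r^2\le m_{r+1}\le m_r^3$, so $\log m_r\ge2^r\log m_0$. The successive values of $\delta$ are thus summable, and $\partial\Phi_r\ge c2^r$. Moreover, $\log m_{r+1}\le2(1+C(\log m_r)^{-1/2})\log m_r$, which gives $\log m_r\le C2^r$.
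\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:p}(a):}
If $\E\e^2\log(1+|\e|)<\infty$, apply Theorem \ref{thm:rep} to the coupling of Theorem \ref{thm:max}. By the Borel--Cantelli lemma the series for $U_k$ has only finitely many nonzero terms, so we obtain a stationary embedding.

Conversely, assume $\BE_0$ and take a stationary embedding from Lemma \ref{lem:stat}. Set
\[
v_j=\E[\e^2;|\e|>2^j]\qmq{and}w_j=\E\min\big(2^{-j}|\e|^3,2^j|\e|\big).
\]
We must show that $\sum_jv_j<\infty$. Let $(m,\Phi)$ be one of the pairs $(m_r,\Phi_r)$ in Lemma \ref{lem:test}, let $n=4^j$, and define
\[
\Delta_j=\E\Phi(B^m)-\E\Phi\big((2^{-j}S_{in})_{0\le i<m}\big).
\]
We bound $\Delta_j$ from both sides for all large $j$, with constants that do not depend on $r$.

\medskip
\noindent1.\ \textit{The lower bound.}
Let $\sigma_j^2$ be the variance of $\e\ind(|\e|\le2^j)$. Then $v_j\le1-\sigma_j^2\le2v_j$, so $v_j/2\le1-\sigma_j\le2v_j$. The $L^1$ Berry--Esseen theorem \cite{LGol} states that the standardized sum of $n$ independent copies of a centered variable $X$ with variance $\sigma^2$ can be coupled to a standard normal variable with mean absolute error at most $\E|X|^3/(\sigma^3\sqrt n)$. Applying it to the truncated and recentered steps, we can couple $S_n$ to $Z\sim\mathcal N(0,1)$ so that
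\begin{align*}
\E\min\big(1,|2^{-j}S_n-\sigma_jZ|\big)&\le4^jP(|\e|>2^j)+2^j\E[|\e|;|\e|>2^j]+C2^{-j}\E[|\e|^3;|\e|\le2^j]\\
&\le Cw_j.
\end{align*}
Use independent copies of this coupling for the $m-1$ increments. The second expectation in $\Delta_j$ is then seen to be within $Cmw_j$ of $\E\Phi(\sigma_jB^m)$. By Lemma \ref{lem:test}, \eqref{eq:second} and Taylor's formula in $\sigma$,
\begin{equation}\label{eq:lower}
\Delta_j\ge cv_j\log m-Cm(v_j^2+w_j).
\end{equation}

\noindent2.\ \textit{The upper bound.}
For an integer $q\ge1$ let
\[
T=\frac1q\sum_{a=0}^{q-1}\Big[\Phi\big((2^{-j}B_{(am+i)n})_{0\le i<m}\big)-\Phi\big((2^{-j}S_{(am+i)n})_{0\le i<m}\big)\Big].
\]
This is a difference of two averages, each of $q$ independent and identically distributed variables bounded by one. Hence $\E|T-\Delta_j|\le2/\sqrt q$. Since $S_k+U_0-B_k=U_k$ and $\Phi\in\mathcal L_m$,
\[
T\le\frac1{qm}\sum_{i=0}^{qm-1}\min(1,2^{-j}|U_{in}|).
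\]
Let $N=qmn$ and $y=6\sqrt N$. Kolmogorov's inequality for $S$ and for $B$ gives $P(\max_{0\le k\le N}|U_k-U_0|>y)\le2/9$. Also $P(|U_0|>y)\le P(|U_0|>2^j)\le1/4$ for large $j$. The event $A=\{\max_{0\le k\le N}|U_k|\le2y\}$ therefore has probability at least $1/2$. From $\Delta_jP(A)\le\E[T;A]+2/\sqrt q$ and stationarity,
\begin{equation}\label{eq:upper}
\Delta_j\le2\,\E\big[\min(1,2^{-j}|U_0|);\ |U_0|\le12\sqrt{qm}\,2^j\big]+\frac4{\sqrt q}.
\end{equation}

\noindent3.\ \textit{Summing over scales.}
Let $J$ be a large power of two, suppose $m\le\sqrt J$, and take $q=J^4$, so that $12\sqrt{qm}\le J^3$. For $x\ge0$ the sum
\[
\sum_{J\le j<2J}\min(1,2^{-j}x)\,\ind(x\le J^32^j)
\]
is always at most $C\log J$. It vanishes if $x>2^{3J}$, and is at most $2^{1-J/2}$ if $x\le2^{J/2}$. Similarly, by separating the cases $|\e|>2^{J/2}$ and $|\e|\le2^{J/2}$,
\[
\sum_{j\ge J}w_j\le4v_{J/2}+2^{1-J/2}.
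\]
Writing $\pi_J=P(2^{J/2}<|U_0|\le2^{3J})$, we conclude from \eqref{eq:lower} and \eqref{eq:upper} that
\begin{equation}\label{eq:final}
\log m\sum_{J\le j<2J}v_j\le C\Big(\pi_J\log J+\frac1J+mv_{J/2}+m\sum_{J\le j<2J}v_j^2\Big).
\end{equation}

We use \eqref{eq:final} twice. First take $m=m_0$. As $v_j\downarrow0$, the last term can be absorbed into the left hand side for large $J$, leaving $Jv_{2J}\le C\log J$. Thus $v_j\le C(\log j)/j$ for $j\ge2$. Next take $m$ to be the largest $m_r$ not exceeding $\sqrt J$. Then $m\ge J^{1/6}$, and \eqref{eq:final} together with the bound just obtained yields
\[
\sum_{J\le j<2J}v_j\le C\Big(\pi_J+\frac{\log J}{\sqrt J}\Big).
\]
As $J$ runs through the powers of two, each value of $|U_0|$ is counted in at most three of the $\pi_J$. The right hand side is therefore summable over these $J$. Hence $\sum_jv_j<\infty$, which is equivalent to $\E\e^2\log(1+|\e|)<\infty$.
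\qed

\end{document}
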